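\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}
\def\Gr{\mathrm{Gr}}
\def\Fl{\mathrm{Fl}}
\def\GL{\mathrm{GL}}
\def\IC{\mathrm{IC}}
\def\cN{\mathcal N}
\def\cF{\mathcal F}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cL{\mathcal L}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cA{\mathcal A}
\def\bD{\mathbb D}
\def\bF{\mathbb F}
\def\bG{\mathbb G}
\def\bP{\mathbb P}
\def\bQ{\mathbb Q}
\def\bZ{\mathbb Z}
\def\pH{{}^{\mathrm p}\!H}
\def\pD{{}^{\mathrm p}\!D}

\begin{document}

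\title[Geometric Satake for quantum $\GL_n$]{A Frobenius-twisted affine Grassmannian and geometric Satake for quantum $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D24, 20G42, 20C08}

\begin{abstract}
We study the affine Grassmannian of lattices over the skew power series ring $k[[\tau]]$, where $\tau a=a^q\tau$. We show that its spherical perverse sheaves, with convolution, are monoidally equivalent to the representations of quantum $\GL_n$ at $v=\sqrt q$. The coefficient field may have positive characteristic, in which case $v$ is a root of unity. We also show that in characteristic zero the corresponding affine flag varieties realize the singular Soergel bimodules of Elias's deformed affine Cartan matrix. This gives a geometric source for Elias's quantum Satake equivalence.
\end{abstract}
\maketitle

The geometric Satake equivalence \cite{MV} identifies the representations of $\GL_n$ with the spherical perverse sheaves on the space of $k[[t]]$-lattices in $k((t))^n$. Tensor product corresponds to convolution. The representations deform to those of the quantum group, and three quantum versions of the equivalence are relevant here:
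\begin{enumerate}
\item Gaitsgory \cite{Ga} replaces spherical sheaves by twisted Whittaker sheaves. The tensor structure no longer comes from convolution.
\item Cautis and Kamnitzer \cite{CK} replace homology by equivariant $K$-theory. This produces equivariant modules over the quantum coordinate algebra. As they point out, it does not single out the maps between representations, because $K$-theory has no analogue of top homology.
\item Elias \cite{E} replaces sheaves by singular Soergel bimodules and deforms the Cartan matrix of type $\widetilde A_{n-1}$. He proved the resulting equivalence for $n=2,3$. Elias and Thomas \cite{ET} proved it for all $n$, in characteristic zero and away from roots of unity.
\end{enumerate}
The third version is purely algebraic. Elias \cite[\S\S1.1--1.3]{E} left open the problem of finding a geometric source for the deformed Cartan matrix, its Soergel bimodules and the quantum Satake equivalence.

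We solve this problem by making the loop variable act through Frobenius. Let $k$ be algebraically closed of characteristic $p$, let $q>1$ be a power of $p$, and let $\Gr$ be the space of lattices in $k((\tau))^n$, where $\tau a=a^q\tau$. Sheaves have coefficients in a finite extension $\Lambda$ of $\bF_\ell$ or $\bQ_\ell$, $\ell\ne p$, containing a square root $v$ of $q$. The results are the following.
\begin{enumerate}
\item (See \S\ref{satake-sec}, Theorem \ref{main}.) The spherical perverse sheaves on $\Gr$, with convolution, are monoidally equivalent to the finite-dimensional representations of quantum $\GL_n$ over $\Lambda$ with parameter $v$. Intersection cohomology sheaves correspond to simple modules and standard sheaves to Weyl modules.
\item (See \S\ref{hecke-sec}, Proposition \ref{hecke}.) The Springer sheaf on the cone of nilpotent Frobenius-semilinear maps has the Iwahori--Hecke algebra with parameter $q$ as its endomorphism algebra.
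\item (See \S\ref{soergel-sec}, Theorem \ref{soergel}.) The equivariant cohomology of the affine flag varieties over $k((\tau))$ gives Elias's Cartan matrix. In characteristic zero it gives a fully faithful functor from Bott--Samelson sheaves onto his singular Bott--Samelson bimodules.
\end{enumerate}

The construction only reaches parameters for which $v^2$ is the image of a prime power. By Dirichlet's theorem this includes every element of $\bF_\ell^\times$, but it excludes roots of unity in characteristic zero. We do not give a geometric construction of the braiding, and we do not know an analogue outside type $A$.

The weight functors and the projective objects representing them are adapted from Mirkovi\'c and Vilonen \cite{MV}. The passage between the Grassmannian and the nilpotent cone follows Lusztig \cite{L1} and Mautner \cite{Mau}, who identified perverse sheaves on the ordinary nilpotent cone with modules over the Schur algebra. The Steinberg variety arguments are modelled on classical Springer theory \cite{CG}, and perfect schemes are used as in Zhu \cite{Z}.

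\section*{Preliminaries}

\subsection{Sheaves}\label{sheaves}
All sheaves are \'etale, all functors are derived, and Tate twists are trivialized. Universal homeomorphisms, in particular perfections, do not change the categories of sheaves. Our stacks are quotients of schemes of finite type by connected linear groups. The perverse $t$-structure is normalized so that $\Lambda[m]$ is perverse on a smooth stack of dimension $m$. Verdier duality is denoted by $\bD$. We use three standard facts.

(F1) Let $h$ be smooth and surjective of relative dimension $r$, with connected fibres. Then $h^*[r]$ is fully faithful on perverse sheaves. A perverse sheaf $B$ is in its image if and only if the adjunction map $h^*(\pH^{-r}h_*B)[r]\to B$ is an isomorphism \cite[4.2.5, 4.2.6]{BBD}.

(F2) Let $f\colon\cC\to\cN$ and $f'\colon\cC'\to\cN$ be representable, and suppose that $\mathcal Z=\cC\times_\cN\cC'$ has dimension at most $m$. By adjunction and base change,
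\[
\Hom\bigl(f_!\Lambda[m],\bD(f'_!\Lambda[m])\bigr)=H^{-2m}(\mathcal Z,\bD\Lambda).
\]
This space has a basis indexed by the $m$-dimensional components of $\mathcal Z$. It surjects onto the corresponding space for any open substack of $\mathcal Z$.

(F3) Let $\bG_m$ act on a normal variety, and let $K$ be an equivariant complex. Let $s^\pm\colon S^\pm\to X$ be the inclusions of the attracting and repelling sets of an isolated fixed point, in either order. Then $H^*(S^+,s^{+!}K)\cong H^*_c(S^-,s^{-*}K)$ \cite[Theorem 1]{B}.

\subsection{Hecke algebras}\label{hecke-prelim}
Let $H_d$ be the Hecke algebra of $\mathfrak S_d$ over $\Lambda$. Its generators $T_1,\dots,T_{d-1}$ satisfy the braid relations and $(T_i-q)(T_i+1)=0$. It acts on $\Lambda[x_1,\dots,x_d]$ by the Demazure--Lusztig operators \cite{L2}
\begin{equation}\label{DL}
T_if=qf+(x_{i+1}-qx_i)\,\frac{f-s_if}{x_i-x_{i+1}}.
\end{equation}
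This action is faithful. Indeed, $T_w$ acts as a nonzero rational function times $w$, plus terms involving shorter permutations.

Compositions may have zero parts. For a composition $\nu$ of $d$, let $M^\nu$ be the right ideal generated by $\sum_{w\in\mathfrak S_\nu}T_w$. Let $c(\mu,\nu)$ be the number of matrices of nonnegative integers with row sums $\mu$ and column sums $\nu$. Then \cite[Chapters 3, 4]{Mat}
\begin{equation}\label{perm}
\begin{gathered}
M^\nu=\{h\in H_d: T_ih=qh\text{ for all }s_i\in\mathfrak S_\nu\},\\
\dim\Hom_{H_d}(M^\mu,M^\nu)=c(\mu,\nu).
\end{gathered}
\end{equation}
Induction from $H_a\otimes H_b$ to $H_{a+b}$ is a monoidal structure on the direct sum of the categories of right $H_d$-modules. Induction is also right adjoint to restriction. The counit $\Ind N\to N$ is the projection onto the identity coset, and these projections are transitive.

\subsection{Quantum $\GL_n$}\label{quantum}
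References for this subsection are \cite{PW,Do,DJ}. Let $\Rep_v\GL_n$ be the category of finite-dimensional comodules over the quantum coordinate algebra of $\GL_n$ over $\Lambda$, and let $V$ be the standard representation. The $R$-matrix makes $V^{\otimes d}$ a right $H_d$-module. Its weight spaces are the $M^\nu$, for the compositions $\nu=(\nu_1,\dots,\nu_n)$ of $d$.

Polynomial representations of degree $d$ are modules over the $q$-Schur algebra $S(n,d)=\End_{H_d}(V^{\otimes d})$. Their tensor product is given by restriction along
\[
S(n,a+b)\subset\End_{H_a\otimes H_b}(V^{\otimes a}\otimes V^{\otimes b})=S(n,a)\otimes S(n,b).
\]
The $T_i$ act by symmetric matrices in the standard basis. Transposition is therefore an anti-automorphism compatible with these inclusions, and we may use right modules.

The simple modules $L(\lambda)$ are indexed by their highest weights, the partitions of $d$ with at most $n$ parts. The Weyl module $\Delta(\lambda)$ is the projective cover of $L(\lambda)$ among modules whose composition factors $L(\mu)$ satisfy $\mu\le\lambda$ in the dominance order. The determinant $L(1^n)$ is invertible, and every representation becomes polynomial after tensoring with a large power of it.

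\subsection{Frobenius modules and lattices}\label{lattices}
Let $F$ be the $q$-th power Frobenius. An \emph{$F$-module} on a $k$-scheme is a vector bundle $E$ with a map $F^*E\to E$. Equivalently, $E$ has an additive operator $\tau$ with $\tau(ae)=a^q\tau(e)$. Let $\cN_d$ be the stack of $F$-modules of rank $d$ with $\tau^d=0$. It is a closed substack of $[\Mat_d/\GL_d]$, for the action $\phi\mapsto g\phi\,(g^{(q)})^{-1}$.

Let $X_d$ parametrize objects $E$ of $\cN_d$ with $n$ sections $e_1,\dots,e_n$ that generate $E$ as an $F$-module. It is a closed subscheme of the Grassmannian of $d$-dimensional quotients of the vector space with basis
\begin{equation}\label{basis}
\tau^je_i,\qquad 1\le i\le n,\quad 0\le j<d.
\end{equation}
It is also open in the vector bundle $E^{\oplus n}$ over $\cN_d$. Hence the forgetful map $h\colon X_d\to\cN_d$ is smooth of relative dimension $nd$, and its nonempty fibres are connected. We put
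\[
\rho=h^*[nd].
\]

For a perfect $k$-algebra $A$, form the skew rings $A[[\tau]]\subset A((\tau))$ and put $L_0=A[[\tau]]^n$. A \emph{lattice} is a left $A[[\tau]]$-submodule $L\subset A((\tau))^n$ such that, for some $N$, we have $\tau^NL_0\subset L\subset\tau^{-N}L_0$ and $\tau^{-N}L_0/L$ is projective over $A$. Let $\Gr$ be the functor of lattices. The map $L\mapsto L_0/L$ identifies the sublattices of $L_0$ of corank $d$ with the perfection of $X_d$. Right multiplication by a power of $\tau$ moves any lattice into $L_0$, so $\Gr$ is an increasing union of perfections of projective schemes.

Lattices are Zariski locally free. To see this, assume $L\subset L_0$. Then $L_0/\tau L$ is an extension of $L_0/\tau L_0$ by $F^*(L_0/L)$, so it is projective over $A$. Therefore $L/\tau L$ is projective of rank $n$, and by completeness a local basis of it lifts to a basis of $L$.

The group $K$ with $K(A)=\GL_n(A[[\tau]])$ acts on $\Gr$. Convolution of $K$-equivariant complexes is defined as usual. On the space of pairs $(L_1,L_2)$, a local basis of $L_1$ turns $L_2$ into a point of $\Gr$. This defines the twisted product $B\,\widetilde\boxtimes\,B'$, and $B*B'$ is its direct image under $(L_1,L_2)\mapsto L_2$. We write $\Perv_K(\Gr)$ for the category of equivariant perverse sheaves with bounded support.

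\section{Geometry of the nilpotent cone}\label{cone-sec}

The next three sections concern perverse sheaves on $\cN_d$. The main points are:
\begin{enumerate}
\item they have an exact monoidal product (Proposition \ref{exact});
\item the Springer sheaf has endomorphism algebra $H_d$ (Proposition \ref{hecke});
\item there are explicit projective generators inside the Springer sheaf (Propositions \ref{weights} and \ref{gamma}).
\end{enumerate}
Section \ref{satake-sec} deduces the Satake equivalence from these facts.

\subsection{Strata}
The ring $k[[\tau]]$ is a noncommutative discrete valuation ring. So the $k$-points of $\cN_d$ are the modules
\[
E(\lambda)=\bigoplus_i k[[\tau]]/(\tau^{\lambda_i}),\qquad\lambda\text{ a partition of }d.
\]
Let $\cO_\lambda$ be the corresponding stratum. We have
\[
\dim\ker(\tau^j|E(\lambda))=\sum_i\min(j,\lambda_i).
\]
By semicontinuity, the union of the $\cO_\mu$ with $\mu\le\lambda$ is closed, and the union of those with $\mu\ge\lambda$ is open. In particular the stratum $\cO_{(d)}$ of cyclic modules is open. A cyclic module has exactly one submodule of each dimension, and its subquotients are cyclic.

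Put $b(\lambda)=\sum(i-1)\lambda_i=\sum\binom{\lambda'_j}2$, where $\lambda'$ is the transpose of $\lambda$. An endomorphism of $E(\lambda)$ sends the $i$-th generator to an arbitrary element of $\ker\tau^{\lambda_i}$. The reduced automorphism group is therefore open in an affine space of dimension $d+2b(\lambda)$. In particular it is connected. It follows that
\begin{equation}\label{dimO}
\dim\cO_\lambda=-d-2b(\lambda)
\end{equation}
and that local systems on $\cO_\lambda$ are constant. The simple perverse sheaves on $\cN_d$ are thus the intersection complexes $\IC_\lambda$ of the strata, and they are self-dual.

\subsection{Filtrations}
For a composition $\nu=(\nu_1,\dots,\nu_r)$ of $d$, let $\cF_\nu$ be the stack of objects of $\cN_d$ with a filtration by $\tau$-stable subbundles
\[
E=E_0\supset E_1\supset\dots\supset E_r=0,\qquad E_{i-1}/E_i\in\cN_{\nu_i}.
\]
There are maps
\[
\prod\cN_{\nu_i}\xleftarrow{\ \beta\ }\cF_\nu\xrightarrow{\ \pi\ }\cN_d,
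\]
and $\pi$ is representable and proper. The stack $\cF_\nu$ is the quotient, by the corresponding parabolic group, of the block triangular matrices with nilpotent diagonal blocks. The space of off-diagonal blocks has the same dimension as the unipotent radical. Hence $\beta$ is smooth of relative dimension $0$.

Let $\cC_\nu\subset\cF_\nu$ be the open substack where all $E_{i-1}/E_i$ are cyclic, and let $f_\nu\colon\cC_\nu\to\cN_d$ be the projection. Put $\widetilde\cN_d=\cC_{(1^d)}=\cF_{(1^d)}$. This is a smooth stack of dimension $-d$. A filtration with cyclic quotients has a unique refinement to a complete flag of submodules. So $\cC_\nu$ is, up to universal homeomorphism, an open substack of $\widetilde\cN_d$.

\begin{lem}\label{steinberg}
The stack $\cC_\mu\times_{\cN_d}\cC_\nu$ has exactly $c(\mu,\nu)$ irreducible components, all of dimension $-d$.
\end{lem}
\begin{proof}
The relative position of the two filtrations is given by the matrix $(a_{ij})$ of dimensions of the bigraded pieces. It has row sums $\mu$ and column sums $\nu$. It suffices to show that each such matrix defines a nonempty irreducible stratum of dimension $-d$.

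Choose two coordinate flags in this position. Let $\mathfrak a$ be the space of matrices preserving both, and $Q$ its group of invertible elements. Coordinate flags are fixed by Frobenius, so the stratum is $[\mathfrak a^\circ/Q]$ for a subset $\mathfrak a^\circ\subset\mathfrak a$.

The space $\mathfrak a$ is the product of the diagonal blocks $\Mat_{a_{ij}}$ with an affine space. Let $\mathfrak a'$ be the subset where every diagonal block is nilpotent and cyclic. It is irreducible, and by \eqref{dimO} it has codimension $\sum a_{ij}=d$. The set $\mathfrak a^\circ$ is the intersection of two open subsets of $\mathfrak a'$: one where the first filtration has cyclic quotients, and one where the second does. The first subset contains the operator which, for each $i$, shifts along the basis vectors of row $i$ in order of increasing $j$. The second is nonempty by symmetry. So $\mathfrak a^\circ$ is dense in $\mathfrak a'$. Since $\dim Q=\dim\mathfrak a$, the lemma follows.
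\end{proof}

\begin{cor}\label{fibres}
The variety of complete flags of submodules of $E(\lambda)$ has dimension $b(\lambda)$. The variety of submodules of type $\nu$ with quotient of type $\mu$ has dimension at most $b(\lambda)-b(\mu)-b(\nu)$.
\end{cor}
\begin{proof}
Let $m$ be the dimension of the first variety. The part of $\widetilde\cN_d\times_{\cN_d}\widetilde\cN_d$ over $\cO_\lambda$ has dimension $2m-d-2b(\lambda)$, so $m\le b(\lambda)$ by Lemma \ref{steinberg}. Conversely, every flag of subspaces refining the filtration by the $\ker\tau^j$ consists of submodules. These flags form a variety of dimension $\sum\binom{\lambda'_j}2=b(\lambda)$.

Each submodule as in the second statement belongs to a family of complete flags of dimension $b(\mu)+b(\nu)$. This gives the bound.
\end{proof}

\subsection{The Hall product}
For complexes $A$ on $\cN_a$ and $B$ on $\cN_b$, use $\cF_{(a,b)}$ to define
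\[
A\odot B=\pi_!\beta^*(A\boxtimes B).
\]
By base change, iterated products are given by the same formula with $\cF_\nu$. So $\odot$ is a monoidal structure on $\bigoplus_dD^b_c(\cN_d)$.

\begin{prop}\label{exact}
The product $\odot$ commutes with $\bD$ and is $t$-exact.
\end{prop}
\begin{proof}
It commutes with $\bD$ because $\pi$ is proper and $\beta$ is smooth of relative dimension $0$. It is therefore enough to prove that it preserves $\pD^{\le0}$.

By \eqref{dimO}, a complex lies in $\pD^{\le0}$ if and only if its stalk at each $E(\lambda)$ lies in degrees at most $|\lambda|+2b(\lambda)$. Let $A,B\in\pD^{\le0}$. Partition the fibre of $\pi$ over $E(\lambda)$ according to the types $\mu$ of the quotient and $\nu$ of the submodule. On one piece, $\beta^*(A\boxtimes B)$ lies in degrees at most $|\lambda|+2b(\mu)+2b(\nu)$. By Corollary \ref{fibres}, its compactly supported cohomology on that piece lies in degrees at most $|\lambda|+2b(\lambda)$.
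\end{proof}

\section{The Hecke algebra}\label{hecke-sec}

The \emph{Springer sheaf} is $\cS_d=\pi_*\Lambda_{\widetilde\cN_d}[-d]=\cS_1^{\odot d}$. It is perverse and self-dual. The quantum parameter enters in the next proposition, through the identity $c_1(F^*\cL)=q\,c_1(\cL)$.

\begin{prop}\label{hecke}
There are isomorphisms $H_d\cong\End(\cS_d)$ with the following properties.
\begin{enumerate}
\item The product $\odot$ induces the standard inclusion $H_a\otimes H_b\subset H_{a+b}$.
\item Each $T_i-q$ vanishes over the open stratum $\cO_{(d)}$.
\end{enumerate}
\end{prop}
\begin{proof}
On $\widetilde\cN_d$ put $\cL_i=E_{i-1}/E_i$ and $x_i=c_1(\cL_i)$. Since $\widetilde\cN_d$ is a vector bundle over the classifying stack of a Borel subgroup,
\[
H^*(\cN_d,\cS_d[d])=H^*(\widetilde\cN_d)=\Lambda[x_1,\dots,x_d].
\]
The algebra $\End(\cS_d)$ acts on this space.

The operator $\tau$ on $E_{i-1}/E_{i+1}$ is given by a map $F^*\cL_i\to\cL_{i+1}$. Its zero locus is a smooth divisor $\cD_i$ of class $x_{i+1}-qx_i$. Along $\cD_i$, every subspace between $E_{i+1}$ and $E_{i-1}$ is a submodule. Forgetting $E_i$ therefore defines a $\bP^1$-bundle $\cD_i\to\overline\cD_i$ of stacks over $\cN_d$. Let $\theta_i\in\End(\cS_d)$ be given by the composite
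\[
\Lambda_{\widetilde\cN_d}\to\Lambda_{\cD_i}\to\Lambda_{\overline\cD_i}[-2]\to\Lambda_{\cD_i}[-2]\to\Lambda_{\widetilde\cN_d},
\]
with all terms pushed forward to $\cN_d$. The four maps are restriction, integration along the fibres, pullback and the Gysin map.

The bundle $\cL_i$ has degree $1$ on the fibres, so integration sends $f$ to $(f-s_if)/(x_i-x_{i+1})$. The Gysin map multiplies by $x_{i+1}-qx_i$. Hence $q+\theta_i$ acts on cohomology by the operator \eqref{DL}.

The image of $\End(\cS_d)$ in the endomorphisms of $\Lambda[x_1,\dots,x_d]$ thus contains $H_d$, which has dimension $d!$. On the other hand, $\dim\End(\cS_d)=d!$ by (F2) and Lemma \ref{steinberg}. So $\End(\cS_d)$ maps isomorphically onto $H_d$, and $T_i=q+\theta_i$.

The four maps are compatible with smooth base change. Hence $\theta_i=\mathrm{id}\odot\theta\odot\mathrm{id}$, where $\theta$ is the endomorphism just defined for $d=2$. This proves (1). Statement (2) holds because the modules parametrized by $\cD_i$ are not cyclic.
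\end{proof}

\section{Weight functors and projectives}\label{weights-sec}

For a composition $\nu$ of $d$ put
\[
J_\nu=f_{\nu!}\Lambda[-d],\qquad\Gamma_\nu=\pH^0J_\nu.
\]
The complex $J_{(m)}$ is the extension by zero of a perverse sheaf on the open stratum, and $J_\nu=J_{(\nu_1)}\odot J_{(\nu_2)}\odot\cdots$. By Proposition \ref{exact}, $J_\nu\in\pD^{\le0}$ and
\[
\Gamma_\nu=\Gamma_{(\nu_1)}\odot\Gamma_{(\nu_2)}\odot\cdots.
\]

\subsection{Exactness}
Let $\nu=(\nu_1,\dots,\nu_n)$. Define $S^\pm_\nu\subset X_d$ by the following conditions for all $i$, where brackets denote the submodule generated:
\begin{align*}
S^+_\nu&:\quad\dim\langle e_i,\dots,e_n\rangle=\nu_i+\dots+\nu_n,\\
S^-_\nu&:\quad\dim\langle e_1,\dots,e_i\rangle=\nu_1+\dots+\nu_i.
\end{align*}
Put $m(\nu)=\sum(n+1-2i)\nu_i$.

\begin{prop}\label{weights}
Let $A$ be a perverse sheaf on $\cN_d$. Then $H^j_c(S^-_\nu,\rho A)$ vanishes for $j\ne m(\nu)$, and is isomorphic to $\Hom(\Gamma_\nu,A)$ for $j=m(\nu)$. The perverse sheaf $\Gamma_\nu$ is projective.
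\end{prop}
Since $n$ is arbitrary, the last statement applies to every composition.
\begin{proof}
\textbf{Step 1}: Put $C=f_\nu^!A$. By adjunction,
\[
H^i(\cC_\nu,C)=\Hom(J_\nu,A[i-d]).
\]
This vanishes for $i<d$ and equals $\Hom(\Gamma_\nu,A)$ for $i=d$.

The filtration $E_{i-1}=\langle e_i,\dots,e_n\rangle$ defines a map $g\colon S^+_\nu\to\cC_\nu$. A point of its fibre is a choice, for each $i$, of a vector $e_i\in E_{i-1}$ generating $E_{i-1}/E_i$. If $\nu_i>0$ this vector must avoid a hyperplane, and otherwise it is arbitrary. So $g$ is smooth of relative dimension $r=\sum i\nu_i$. Moreover, if $T'$ is the torus scaling the $e_i$ with $\nu_i>0$, then $[S^+_\nu/T']\to\cC_\nu$ is a bundle of affine spaces. This gives a spectral sequence
\begin{equation}\label{ss}
H^a(BT')\otimes H^b(S^+_\nu,g^*C)\Longrightarrow H^{a+b}(\cC_\nu,C).
\end{equation}
Its lowest nonzero term survives. Hence $H^b(S^+_\nu,g^*C)$ vanishes for $b<d$ and equals $\Hom(\Gamma_\nu,A)$ for $b=d$.

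Let $s\colon S^+_\nu\to X_d$ be the inclusion. Since $hs=f_\nu g$,
\[
s^!\rho A=s^!h^!A[-nd]=g^*C[2r-nd]=g^*C[d-m(\nu)].
\]
Therefore
\begin{equation}\label{lower}
H^j(S^+_\nu,s^!\rho A)=0\quad\text{for }j<m(\nu).
\end{equation}

\textbf{Step 2}: Let $\bar\nu$ be $\nu$ read backwards. Reversing the order of the generators preserves $\rho A$ and carries $S^-_\nu$ to $S^+_{\bar\nu}$. Also $m(\bar\nu)=-m(\nu)$. Applying \eqref{lower} to $\bar\nu$ and $\bD A$, and dualizing, we get
\begin{equation}\label{upper}
H^j_c(S^-_\nu,\rho A)=0\quad\text{for }j>m(\nu).
\end{equation}

\textbf{Step 3}: Let $\bG_m$ act on $X_d$ by scaling $e_i$ with weight $q^{d(i-1)}$. The map $h$ is invariant, so $\rho A$ is equivariant. The action extends to the ambient Grassmannian, with weight $q^{d(i-1)+j}$ on the vector $\tau^je_i$ of \eqref{basis}. These weights strictly increase in the lexicographic order on $(i,j)$.

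The two limits of a quotient $E$ are therefore coordinate quotients. They are found by choosing a basis of $E$ greedily from the $\tau^je_i$, once in increasing order and once in decreasing order. In either order, the vectors met before those with index $i$ span a submodule $E'$. The vectors $\tau^je_i$ that are chosen are then exactly those which are nonzero in $E/E'$. It follows that $S^+_\nu$ and $S^-_\nu$ are the two Bia\l ynicki-Birula cells of the fixed point $\bigoplus k[[\tau]]e_i/(\tau^{\nu_i}e_i)$, intersected with $X_d$.

By (F3), applied on the Grassmannian, the groups in \eqref{lower} and \eqref{upper} are isomorphic in every degree. So both are concentrated in degree $m(\nu)$, which proves the first statement.

Now $H^b(S^+_\nu,g^*C)=0$ for $b\ne d$. Since $H^1(BT')=0$, the sequence \eqref{ss} gives $H^{d+1}(\cC_\nu,f_\nu^!A)=0$ for every perverse $A$. Hence the functor $\Hom(\Gamma_\nu,-)=H^d(\cC_\nu,f_\nu^!-)$ is exact.
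\end{proof}

\subsection{Maps between projectives}
The identification of $\cC_\nu$ with an open substack of $\widetilde\cN_d$ gives a map $J_\nu\to\cS_d$, and hence a map $\iota_\nu\colon\Gamma_\nu\to\cS_d$. It is the $\odot$-product of the $\iota_{(\nu_i)}$. Let $\nu^+$ be the partition obtained by sorting $\nu$.

\begin{prop}\label{gamma}
\begin{enumerate}
\item If $\Hom(\Gamma_\nu,\IC_\lambda)\ne0$ then $\nu^+\le\lambda$. Moreover $\Hom(\Gamma_\lambda,\IC_\lambda)\ne0$. In particular the $\Gamma_\nu$ generate $\Perv(\cN_d)$.
\item $\dim\Hom(\Gamma_\mu,\Gamma_\nu)=c(\mu,\nu)$.
\item $\iota_\nu$ is injective.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A module in the image of $f_\nu$ satisfies $\dim\ker\tau^j\le\sum_i\min(j,\nu_i)$, so its type is $\ge\nu^+$. Thus $J_\nu$ is an extension by zero from the open set of types $\ge\nu^+$. This set meets the support of $\IC_\lambda$ only if $\nu^+\le\lambda$.

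For $\nu=\lambda$ the intersection is $\cO_\lambda$. On this stratum $J_\lambda$ lies in degrees at most $d+2b(\lambda)$, and $\IC_\lambda$ is the constant sheaf placed in that degree. So $\Hom(J_\lambda,\IC_\lambda)$ is dual to $H^{2b(\lambda)}_c$ of the fibre of $f_\lambda$ over $E(\lambda)$. We must show that this fibre has dimension $b(\lambda)$.

The upper bound is Corollary \ref{fibres}. For the lower bound, note that $E\mapsto\Hom_k(E,k)$, with $(\tau\varphi)(e)=\varphi(\tau e)^{1/q}$, exchanges submodules and quotients and preserves types. So we may instead count increasing filtrations with successive quotients cyclic of lengths $\lambda_1,\lambda_2,\dots$, for a $q^{-1}$-semilinear operator. Dimensions are computed on perfections. The first submodule is generated by a vector not killed by $\tau^{\lambda_1-1}$, so it moves in a family of dimension $d-\lambda_1$. It is a direct summand, and the quotient has type $(\lambda_2,\lambda_3,\dots)$. By induction the filtrations form a family of dimension $\sum_i\sum_{j>i}\lambda_j=b(\lambda)$.

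(2) The simple objects are self-dual, so $\Gamma_\nu$ and $\bD\Gamma_\nu$ have the same composition factors. Since $\Gamma_\mu$ is projective,
\[
\dim\Hom(\Gamma_\mu,\Gamma_\nu)=\dim\Hom(\Gamma_\mu,\bD\Gamma_\nu)=\dim\Hom(J_\mu,\bD J_\nu).
\]
The last number is $c(\mu,\nu)$ by (F2) and Lemma \ref{steinberg}.

(3) We show that the dual map $\bD\cS_d\to\bD\Gamma_\nu$ is surjective. By (1) this can be checked after applying the functors $\Hom(\Gamma_\mu,-)$. The resulting map is the restriction in (F2) from $\cC_\mu\times_{\cN_d}\widetilde\cN_d$ to its open substack $\cC_\mu\times_{\cN_d}\cC_\nu$, which is surjective.
\end{proof}

\section{From sheaves to representations}\label{satake-sec}

We will show that polynomial representations and spherical sheaves on $\coprod X_d$ are the same monoidal quotient of $\bigoplus_d\Perv(\cN_d)$. We then invert the determinant on both sides.

For $A\in\Perv(\cN_d)$, let $\Psi(A)=\Hom(\cS_d,A)$, a right $H_d$-module. The functor $\Psi$ is exact, because $\cS_d=\Gamma_{(1^d)}$ is projective. By Proposition \ref{hecke}(1) there is a natural and associative map
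\begin{equation}\label{lax}
\Ind(\Psi A\otimes\Psi B)\to\Psi(A\odot B),\qquad(f\otimes g)\otimes h\mapsto(f\odot g)\circ h.
\end{equation}

\begin{prop}\label{schur}
We have $\Psi(\Gamma_\nu)=M^\nu$. On finite direct sums of the $\Gamma_\nu$, the functor $\Psi$ is fully faithful and \eqref{lax} is an isomorphism.
\end{prop}
\begin{proof}
By Proposition \ref{gamma}, $\iota_\nu$ identifies $\Psi(\Gamma_\nu)$ with a right ideal of $H_d$ of dimension $c((1^d),\nu)=\dim M^\nu$. A map from $\Gamma_{(m)}$ to a perverse sheaf is determined by its restriction to the open stratum. So Proposition \ref{hecke} gives $(T_i-q)\circ\iota_\nu=0$ for $s_i\in\mathfrak S_\nu$. By \eqref{perm} the ideal is contained in $M^\nu$, and hence equals it. For $A=\Gamma_\mu$ and $B=\Gamma_\nu$, the map \eqref{lax} is then the usual isomorphism $\Ind(M^\mu\otimes M^\nu)\cong M^{(\mu,\nu)}$.

Let $\varphi\colon\Gamma_\mu\to\Gamma_\nu$ be nonzero. Its image contains a simple object $I$, which embeds in $\cS_d$. By self-duality $I$ is also a quotient of $\cS_d$, so $\Psi(I)\ne0$. Exactness now gives $\Psi(\varphi)\ne0$. Thus $\Psi$ is injective on $\Hom(\Gamma_\mu,\Gamma_\nu)$. It is bijective because source and target both have dimension $c(\mu,\nu)$.
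\end{proof}

Put $P_d=\bigoplus\Gamma_\nu$, where $\nu$ runs over the compositions $(\nu_1,\dots,\nu_n)$ of $d$. Fix an isomorphism $\Psi(P_d)\cong V^{\otimes d}$ carrying $\Psi(\Gamma_\nu)$ to the weight space of $\nu$. Then $\End(P_d)=S(n,d)$, and
\[
\Omega(A)=\Hom(P_d,A)
\]
is a polynomial representation with weight spaces $\Hom(\Gamma_\nu,A)$. Let $\mathcal I_d\subset\Perv(\cN_d)$ be the Serre subcategory generated by the $\IC_\lambda$ for which $\lambda$ has more than $n$ parts.

\begin{prop}\label{omega}
The functor $\Omega$ is monoidal. It induces an equivalence of $\Perv(\cN_d)/\mathcal I_d$ with the polynomial representations of degree $d$, and it sends $\IC_\lambda$ to $L(\lambda)$ when $\lambda$ has at most $n$ parts.
\end{prop}
\begin{proof}
The object $P_d$ is projective, in a category with objects of finite length and finite-dimensional $\Hom$ spaces. So $\Omega$ induces an equivalence of the quotient by its kernel with the finite-dimensional right $\End(P_d)$-modules. By Proposition \ref{gamma}(1) the kernel is $\mathcal I_d$, and each remaining $\IC_\lambda$ goes to a simple module of highest weight $\lambda$.

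The unit of the adjunction in \S\ref{hecke-prelim} is a map
\[
V^{\otimes(a+b)}\to\Ind(V^{\otimes a}\otimes V^{\otimes b}).
\]
By Proposition \ref{schur} it comes from a unique map $\eta\colon P_{a+b}\to P_a\odot P_b$. Define
\begin{equation}\label{mon}
\Omega(A)\otimes\Omega(B)\to\Omega(A\odot B),\qquad f\otimes g\mapsto(f\odot g)\circ\eta.
\end{equation}
This map is $S(n,a+b)$-linear because the unit is natural. It is associative because the adjunctions are transitive. For $A=\Gamma_\mu$ and $B=\Gamma_\nu$ it is the adjunction isomorphism
\[
\Hom_{H_a\otimes H_b}(V^{\otimes a}\otimes V^{\otimes b},M^\mu\otimes M^\nu)\cong\Hom_{H_{a+b}}\bigl(V^{\otimes(a+b)},\Ind(M^\mu\otimes M^\nu)\bigr).
\]
Both sides of \eqref{mon} are exact in each variable, and every perverse sheaf has a presentation by sums of the $\Gamma_\nu$. So \eqref{mon} is always an isomorphism.
\end{proof}

\begin{prop}\label{descent}
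The functor $\rho$ induces an equivalence
\[
\Perv(\cN_d)/\mathcal I_d\simeq\Perv_K(X_d),
\]
and it is monoidal from $\odot$ to convolution.
\end{prop}
\begin{proof}
The image of $h$ is the open substack $\mathcal U$ of modules generated by $n$ elements. Restriction identifies $\Perv(\cN_d)/\mathcal I_d$ with $\Perv(\mathcal U)$. By (F1), the latter embeds fully faithfully in $\Perv_K(X_d)$.

The group $K$ acts on $X_d$ through the connected group $K_d=\GL_n(k[\tau]/\tau^d)$, which replaces the generators $e_i$ by $\sum_jg_{ij}e_j$. Consider
\[
\alpha\colon K_d\times X_d\to X_d\times_{\mathcal U}X_d,\qquad(g,x)\mapsto(x,gx).
\]
For fixed $x=(E,e)$, the map $g\mapsto ge$ from $\Mat_n(k[\tau]/\tau^d)$ to $E^n$ is linear and surjective. So $\alpha$ is smooth, and its fibres are open subsets of affine spaces. They are nonempty: two systems of generators of $E/\tau E$ differ by an element of $\GL_n(k)$, and the remaining error lies in $\tau E$ and can be corrected by a matrix divisible by $\tau$. In particular, the $K$-orbits are the preimages of the strata.

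Let $B\in\Perv_K(X_d)$. Equivariance gives $\alpha^*\mathrm{pr}_1^*B\cong\alpha^*\mathrm{pr}_2^*B$, so $\mathrm{pr}_1^*B\cong\mathrm{pr}_2^*B$ by (F1). By smooth base change, the adjunction map in (F1) for $h$ and $B$ pulls back under $\mathrm{pr}_1$ to the adjunction map for $\mathrm{pr}_2$ and $\mathrm{pr}_1^*B$. The latter is an isomorphism. So the former is too, and $B$ descends to $\mathcal U$.

Finally, the space of chains $L_0\supset L_1\supset L_2$ with coranks $a$ and $b$ is the perfection of $X_{a+b}\times_{\cN_{a+b}}\cF_{(a,b)}$. On it, $\rho A\,\widetilde\boxtimes\,\rho B$ is the pullback of $(A\boxtimes B)[n(a+b)]$ along $(L_1,L_2)\mapsto(L_0/L_1,L_1/L_2)$. Proper base change gives $\rho A*\rho B\cong\rho(A\odot B)$. The same description for chains of three steps shows that these isomorphisms are associative.
\end{proof}

These three propositions give the Satake equivalence.

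\begin{thm}\label{main}
Convolution preserves $\Perv_K(\Gr)$, and there is a $\Lambda$-linear equivalence of abelian monoidal categories
\[
(\Perv_K(\Gr),*)\simeq(\Rep_v\GL_n,\otimes).
\]
For $\lambda_1\ge\dots\ge\lambda_n$, it sends the intersection complex of the orbit $\Gr_\lambda$ of $\bigoplus k[[\tau]]\tau^{\lambda_i}e_i$ to $L(\lambda)$.
\end{thm}
\begin{proof}
By Propositions \ref{omega} and \ref{descent}, $\rho$ and $\Omega$ are monoidal functors that localize $\bigoplus_d\Perv(\cN_d)$ at the same class of morphisms. Functors and natural transformations, in any number of variables, descend through such a localization. We obtain a monoidal equivalence between $\bigoplus_d\Perv_K(X_d)$ and the polynomial representations. It matches the simple objects as stated.

Let $D$ be the skyscraper sheaf at $\tau L_0$. It corresponds to the determinant, and the skyscraper at $\tau^{-1}L_0$ is its inverse. Convolution with $D$ on either side is the direct image under one of the automorphisms $L\mapsto\tau L$ and $L\mapsto L\tau$ of $\Gr$. For $B,B'\in\Perv_K(\Gr)$ and $m\gg0$, the sheaves $D^m*B$ and $B'*D^m$ are supported on sublattices of $L_0$. Hence
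\[
B*B'=D^{-m}*(D^m*B)*(B'*D^m)*D^{-m}
\]
is perverse.

It remains to extend the equivalence. Let $\cA$ be either of the two categories in the theorem, $\cA^+$ its polynomial part and $D$ its determinant. We claim that the monoidal category $\cA$ is determined by $(\cA^+,D)$. The full subcategory $D^m\otimes\cA^+\subset\cA^+$ is a right $\cA^+$-module category, freely generated by $D^m$. So $Y\mapsto(Y\otimes-)$ is an equivalence from the category of $Y\in\cA$ with $Y\otimes D^m\in\cA^+$ to the category of module functors $D^m\otimes\cA^+\to\cA^+$. Every $Y$ satisfies this condition for large $m$. Thus $\cA$ is the direct limit over $m$ of these functor categories, and its tensor product is composition of functors. This proves the claim and the theorem.
\end{proof}

\begin{cor}
Let $\lambda$ be a partition with at most $n$ parts, and let $j\colon\Gr_\lambda\to\Gr$ be the inclusion.
\begin{enumerate}
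\item The sheaf $\pH^0(j_!\Lambda[\dim\Gr_\lambda])$ corresponds to the Weyl module $\Delta(\lambda)$.
\item The weight $\nu$ has multiplicity $\dim H^{m(\nu)}_c(S^-_\nu,\rho\,\IC_\lambda)$ in $L(\lambda)$.
\item $\dim L(\lambda)=\dim IH^*(\overline{\Gr_\lambda},\Lambda)$.
\end{enumerate}
\end{cor}
\begin{proof}
The orbit $\Gr_\lambda$ is open in the closed union of the $\Gr_\mu$ with $\mu\le\lambda$. On sheaves supported there, the object in (1) represents the stalk along $\Gr_\lambda$. So it is the projective cover of the simple object indexed by $\lambda$, and this property characterizes $\Delta(\lambda)$. Statement (2) is Proposition \ref{weights}. Statement (3) follows from (2), since the $S^-_\nu$ form a Bia\l ynicki-Birula decomposition of $X_d$ and all the $m(\nu)$ have the same parity.
\end{proof}

When $n\ge d$, the multiplicities $[\Delta(\lambda):L(\mu)]$ in characteristic $\ell$ are decomposition numbers of the unipotent characters of $\GL_d(\bF_q)$ \cite{DJ}. These numbers are therefore determined by the singularities of $\Gr$.

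\begin{example}
Let $n=d=2$. The chains $L_0\supset L_1\supset L_2$ form a ruled surface over $\bP^1$. Its map to $X_2$ contracts the curve $L_2=\tau L_0$ and is bijective elsewhere. This curve has class $x_2-qx_1$, so its self-intersection is
\[
-(1+q)=-v\,(v+v^{-1}).
\]
For the ordinary affine Grassmannian the number is $-2$. Accordingly, $V\otimes V$ is indecomposable exactly when $q+1=0$ in $\Lambda$.
\end{example}

\section{Soergel bimodules}\label{soergel-sec}

This section identifies the bimodules attached to $k((\tau))$ with those of \cite{E}. We assume $n\ge2$.

\subsection{The Cartan matrix}
Let $J\subset\bZ/n$ be nonempty. A \emph{$J$-chain} is a decreasing family of lattices $L_j$, indexed by the integers with residue in $J$, such that $L_{j+n}=\tau L_j$ and $L_j$ has virtual corank $j$ in the standard lattice. Let $\Fl_J$ be the space of $J$-chains, and let $K_J$ be the stabilizer of the standard coordinate chain. The group $K_J$ is an extension of a product of general linear groups by a pro-unipotent group. For $J=\bZ/n$ it is the Iwahori subgroup.

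On complete chains put $x_i=c_1(L_{i-1}/L_i)$ for $i\in\bZ$. The operator $\tau$ identifies $F^*(L_{i-1}/L_i)$ with $L_{i+n-1}/L_{i+n}$. So the Iwahori-equivariant cohomology of a point is
\[
R=\Lambda[x_1,\dots,x_n],\qquad\text{with }x_{i+n}=q\,x_i.
\]
The affine symmetric group $W$ acts on $R$ by $w(x_i)=x_{w(i)}$. The $K_J$-equivariant cohomology of a point is the ring $R_J$ of invariants under $W_J=\langle s_i:i\notin J\rangle$.

Take as simple roots $\alpha_i=x_i-x_{i+1}$ for $i<n$, and $\alpha_n=v^{-1}(x_n-qx_1)$. Put $a_{ij}=(\alpha_j-s_i\alpha_j)/\alpha_i$. For $n=2$ one finds $a_{12}=a_{21}=-(v+v^{-1})$. For $n\ge3$ one finds the Cartan matrix of type $\widetilde A_{n-1}$, except that
\[
a_{1,n}=a_{n,n-1}=-v,\qquad a_{n,1}=a_{n-1,n}=-v^{-1}.
\]
This is the exotic Cartan matrix of \cite[\S1.2]{E}, with parameter $v^{-1}$.

\subsection{Bott--Samelson sheaves}
Let $\mathbf J=(J_0,\dots,J_r)$ be a sequence of nonempty subsets in which, of any two consecutive terms, one contains the other. Let $Y_{\mathbf J}$ be the space of sequences $(C_0,\dots,C_r)$ such that $C_i\in\Fl_{J_i}$, the chain $C_0$ is standard, and consecutive chains agree in their common indices. It is a tower of partial flag bundles.

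Let $\cB_{\mathbf J}$ be the direct image of the constant sheaf under $Y_{\mathbf J}\to\Fl_{J_r}$, viewed as a $K_{J_0}$-equivariant complex. Convolution of these complexes corresponds to concatenation of sequences. By the flag bundle formula, the equivariant cohomology of $\cB_{\mathbf J}$ is the singular Bott--Samelson bimodule
\[
B_{\mathbf J}=R_{J_0\cup J_1}\otimes_{R_{J_1}}R_{J_1\cup J_2}\otimes_{R_{J_2}}\dots\otimes_{R_{J_{r-1}}}R_{J_{r-1}\cup J_r}.
\]
In particular, cohomology carries convolution of these complexes to tensor product of bimodules.

\begin{thm}\label{soergel}
Suppose that $\Lambda$ has characteristic zero, and that $\mathbf J$ and $\mathbf J'$ have the same first term and the same last term. Then equivariant cohomology gives an isomorphism
\[
\bigoplus_m\Hom(\cB_{\mathbf J'},\cB_{\mathbf J}[m])\cong\Hom_{\mathrm{bimod}}(B_{\mathbf J'},B_{\mathbf J}).
\]
\end{thm}
\begin{proof}
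For $J\subset J'$, the complexes $\cB_{(J,J')}$ and $\cB_{(J',J)}$ are the kernels of direct and inverse image along the flag bundle $BK_{J'}\to BK_J$. They are therefore biadjoint up to shift. Cohomology respects convolution, so it preserves these adjunctions. We may thus assume that $\mathbf J'=(J)$, so that $\cB_{\mathbf J'}$ is the skyscraper at the standard chain.

Put $Y=Y_{\mathbf J}$. Let $Z\subset Y$ be the fibre over the standard chain, and let $U$ be its complement. We must show that the equivariant cohomology of $Y$ with supports in $Z$ maps isomorphically onto
\[
\{b\in B_{\mathbf J}: fb=bf\text{ for all }f\in R_J\}.
\]
Since $R$ is free over $R_J$, we may check this in cohomology equivariant for the diagonal torus $T$.

The Bruhat decomposition holds over the skew field $k((\tau))$ \cite[\S10.2]{BT}. The Iwahori orbits on $\Fl_J$ are indexed by $W/W_J$, and each contains one coordinate chain. These chains are the $T$-fixed points. For $J\subset J'$, each orbit in $\Fl_{J'}$ is a bundle of affine spaces over its image in $\Fl_J$, the fibres being ordinary Bruhat cells.

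Partition $Y$ according to the orbits of $C_1,\dots,C_r$. The pieces are iterated bundles of affine spaces, and both $Z$ and $U$ are unions of pieces. By Poincar\'e duality on $Y$, we get an exact sequence of free $R$-modules concentrated in even degrees,
\[
0\to H^*_{T,Z}(Y)\to H^*_T(Y)\to H^*_T(U)\to0.
\]
By the localization theorem, the last two terms embed in the cohomology of the respective fixed point sets. So $H^*_{T,Z}(Y)$ consists of the classes that vanish at all fixed points of $U$.

At a fixed point lying over $wW_J$, the class $fb-bf$ restricts to $(f-wf)\,b$. In characteristic zero the elements $x_i\in R$, $i\in\bZ$, are pairwise distinct. The ring $R_J$ contains the symmetric functions of each block of variables between two consecutive indices of a $J$-chain. So $w$ fixes $R_J$ pointwise only if it preserves every block, that is, only if $w\in W_J$. Hence $b$ commutes with $R_J$ if and only if it vanishes at all fixed points of $U$.
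\end{proof}

\end{document}
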